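\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\F}{\mathscr F}
\newcommand{\ups}{\upsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Bar}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Mut}{Mut}
\DeclareMathOperator{\id}{id}

\newtheorem{result}{Main Result}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Fukaya category and the algebra of the infrared]{Fukaya category of Landau-Ginzburg model and the algebra of the infrared}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the algebra of the infrared of Gaiotto, Moore and Witten carries exactly the same information as the Fukaya-Seidel category. For every perverse schober on the plane with generic singular set, and in particular for every such Lefschetz fibration, we construct a Maurer-Cartan element whose deformation is the Fukaya-Seidel category. This proves a conjecture of Kapranov, Soibelman and Soukhanov. The element is given by a closed formula, is supported on triangles, and is defined over any commutative ring. It is unique up to gauge equivalence, and every Maurer-Cartan element is equivalent to one of this form. Rotation of the half-plane acts by mutation.
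\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In homological mirror symmetry, the A-model of a Landau-Ginzburg (LG) system $(M,h,W)$ is its Fukaya-Seidel category. This category has two descriptions. In the first, one draws parallel rays from the critical values of $W$ and takes the Floer theory of the Lefschetz thimbles over them. This goes back to Seidel \cite{Se}, and it was set up in terms of the Witten equation by Haydys \cite{Ha}, Fan-Jiang-Yang \cite{FJY} and Wang \cite{Wa}. The second is the algebra of the infrared of Gaiotto-Moore-Witten \cite{GMW}. Its data are the solitons, which lie over the straight segments between critical values, and one tensor for each convex polygon formed by these segments. The comparison of the two descriptions is one of the stated aims of \cite{FJY}.

We recall the second description. Let $A=\{a_1,\dots,a_r\}$ be the critical values, numbered from left to right, and let $N_{ij}$ be the complex of solitons over $[a_i,a_j]$. For a polygonal path $\gamma$, let $N(\gamma)$ be the tensor product along its edges. A convex polygon $Q$ with vertices in $A$ has a lower boundary $\lambda_Q$ and an upper boundary $\ups_Q$. One considers maps $\beta_Q:N(\lambda_Q)\to N(\ups_Q)$ which satisfy the Maurer-Cartan equation
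$$
d\beta_Q+\sum_P\beta_P=0 .
$$
Here $P$ runs over the coarse subdivisions of $Q$, and $\beta_P$ is the composite of the maps attached to the cells. We call $(N,\beta)$ an \emph{infrared datum}. It determines an $A_\infty$ algebra $R(N,\beta)$, which is a sum over the paths that bend only downward.

Kapranov-Kontsevich-Soibelman conjectured that counts of solutions of the Witten equation give such a $\beta$, and that $R(N,\beta)$ is the Fukaya-Seidel category \cite[Conjecture 14.10]{KKS}. Kapranov-Soibelman-Soukhanov replaced $W$ by an arbitrary perverse schober, and $N_{ij}$ by its transport functors along the segments. They conjectured that every schober has a Maurer-Cartan element, canonical up to gauge equivalence, for which $R(N,\beta)$ is the Fukaya-Seidel monad \cite[\S5.5]{KSS}.

In this paper, we prove the latter conjecture and its converse. We treat a Fukaya-Seidel category as a directed algebra $B$. The transport along $[a_i,a_j]$ is then the part $T_{ij}(B)$ of the bar complex whose breaks lie above the segment. We assume that $A$ is generic in the sense of Definition \ref{generic}, which is the condition under which the Maurer-Cartan equation is defined.

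\begin{result}[Theorem \ref{cubic}]
For every directed dg algebra $B$ there are an explicit Maurer-Cartan element $\beta_B$ on $T(B)$ and an explicit $A_\infty$ quasi-isomorphism
$$
B\longrightarrow R(T(B),\beta_B).
$$
The element $\beta_B$ vanishes on all polygons other than triangles.
\end{result}

On a triangle, $\beta_B$ either composes a bar word at the middle vertex or cuts it there. It then discards the words with a break inside the triangle. This last step does not commute with the differential, and the error is exactly the cubic term of the Maurer-Cartan equation.

\begin{result}[Theorem \ref{classification}]
The assignment $(N,\beta)\mapsto R(N,\beta)$ is a bijection from equivalence classes of infrared data to quasi-isomorphism classes of directed $A_\infty$ algebras. If $B$ and models $N_{ij}$ of its transports are fixed, the corresponding $\beta$ is unique up to gauge equivalence.
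\end{result}

\begin{result}[Theorem \ref{rotation}, Corollaries \ref{morse-rotation} and \ref{wall}]
When the half-plane rotates, the infrared datum changes only by passing to adjoints, and $R(N,\beta)$ changes by mutation. When a critical value crosses a segment, the transport along that segment changes by a mapping cone.
\end{result}

Several parts of this picture were known. The closest result is the Universality Theorem of \cite{KKS}, which identifies the $L_\infty$ algebra of polygons with a directed Hochschild complex of the undeformed algebra. It describes the deformations of that algebra, but does not show that the Fukaya-Seidel category is one of them. Our Section \ref{sec-unique} uses the same contraction of the bar complex, together with obstruction theory in the manner of \cite{GM}. In \cite{KSS}, each component of the Fukaya-Seidel monad is built from the expected tensor products by a Postnikov system. The compatibility with the product was left as the conjecture above; see also the survey \cite{KSo}. Rotation and wall-crossing were studied in \cite{GMW}, and the mapping cone formula is due to Khan-Moore \cite{KM}. Related constructions are given in \cite{So,Li}.

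The contributions of this paper are as follows. First, we construct the Maurer-Cartan element for arbitrary categories of vanishing cycles and over any commutative ring. Second, we show that there are no other Maurer-Cartan elements. Thus the theories of \cite{GMW} are classified by directed categories, which lifts the Cecotti-Vafa correspondence \cite{CV} between soliton numbers and Stokes matrices to categories. Third, we show that every theory is equivalent to one with only trivalent vertices.

Our argument is algebraic. We do not construct moduli spaces of solutions of the Witten equation, and we do not claim that $\beta_B$ counts them. Main Result 2 does show that any count which recovers the Fukaya-Seidel category gives a datum equivalent to ours.

The paper is arranged as follows. Section \ref{sec-alg} introduces directed algebras and their transports. Sections \ref{sec-sub} and \ref{sec-mc} recall the algebra of the infrared, with proofs and with signs. Section \ref{sec-cubic} constructs the Maurer-Cartan element, and Section \ref{sec-unique} proves the classification. Section \ref{sec-rot} treats rotation and wall-crossing. The last section applies these results to schobers and to LG models.

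\section{Directed algebra and rectilinear transport}\label{sec-alg}

Fix a commutative ring $\kk$. We use cohomological gradings and the Koszul sign rule. Let $A=\{a_1,\dots,a_r\}\subset\R^2$ satisfy $x(a_1)<\dots<x(a_r)$, with no three points on a line. We often write $i$ for $a_i$.

For each $i$, fix a small dg category $\Phi_i$ whose morphism complexes are h-projective over $\kk$. A \emph{bimodule of type $ij$} is an h-projective $\Phi_i$-$\Phi_j$-bimodule, and $\otimes$ is taken over the middle category. These bimodules are closed under shifts, cones and tensor products. Quasi-isomorphisms between them are homotopy equivalences. In the \emph{Morse case}, every $\Phi_i$ is $\kk$ and we use bounded complexes of finitely generated projective modules.

\subsubsection*{Paths}
A \emph{path} from $i$ to $j$ is a polygonal line $\gamma$ with vertices $i=v_0<\dots<v_n=j$. We identify it with its set of vertices and put $|\gamma|=n$. For a collection $X=(X_{ij})_{i<j}$ of bimodules, let
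$$
X(\gamma)=X_{v_0v_1}\otimes\dots\otimes X_{v_{n-1}v_n}.
$$
An inner vertex is \emph{low} if it lies below the segment joining its two neighbours, and \emph{high} otherwise. A path is a \emph{cup} if all its inner vertices are low, and a \emph{cap} if they are all high. The segment $[ij]$ is both. Let $S(\gamma)$ be the set of points of $A$ which lie strictly above $\gamma$ and between its ends. Put $S_{ij}=S([ij])$.

\subsubsection*{Bar complex}
Let $\theta_v$, $v\in A$, be exterior variables of degree $-1$. Write $\theta_I$ for their product over a subset $I$, and $\partial_v=\partial/\partial\theta_v$. Put
$$
\Br(B)_{ij}=\bigoplus_{I\subset\{i+1,\dots,j-1\}}\theta_I\,B(\{i,j\}\cup I).
$$
The elements of $I$ are called \emph{breaks}.

\begin{df}
A \emph{directed $A_\infty$ algebra} is a collection $B$ with maps $\mu:\Br(B)_{ij}\to B_{ij}$ of degree one. The unbroken component $\mu^1$ is the differential of $B_{ij}$. We require $b^2=0$, where $b$ applies $\mu$ in all ways to one block of consecutive factors.

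A \emph{morphism} consists of maps $F:\Br(B)_{ij}\to B'_{ij}$ of degree zero such that $\widehat F$ commutes with $b$. Here $\widehat F$ cuts a word in all ways at some of its breaks, and applies $F$ to every block. The morphism is a \emph{quasi-isomorphism} if its unbroken components are.
\end{df}

For a dg algebra we have $b=d+\sum_v\partial_vc_v$, where $c_v$ is composition at $v$. We use two standard facts \cite{Le}. A quasi-isomorphism has a homotopy inverse. Every directed $A_\infty$ algebra is quasi-isomorphic to a dg algebra, namely the cobar construction of its bar complex.

\begin{df}
The \emph{rectilinear transport} $T_{ij}(B)$ is the subcomplex of $\Br(B)_{ij}$ spanned by the terms with $I\subset S_{ij}$.
\end{df}

This is the morphism complex in the Drinfeld quotient \cite{Dr} by the objects lying above the segment. Its geometric meaning is explained in Section \ref{sec-app}. A morphism $F$ restricts to maps $T_{ij}(F)$, and homotopic morphisms give homotopic maps.

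\begin{lm}\label{detect}
A morphism $F$ is a quasi-isomorphism if and only if all $T_{ij}(F)$ are.
\end{lm}

\begin{proof}
The quotient of $T_{ij}(B)$ by the subcomplex $B_{ij}$ is filtered by tensor products of components on shorter intervals. Use induction on $j-i$.
\end{proof}

\begin{lm}\label{homotopy}
Let $F:B\to B'$ be a morphism. Let $Z:\Br(B)_{ij}\to B'_{ij}$ have degree $-1$, for one pair $i<j$. Then there is a morphism $F'$ which equals $F+\mu^1Z+Zb$ on $[i,j]$, equals $F$ on the intervals not containing $[i,j]$, and induces homotopic maps on all transports.
\end{lm}

\begin{proof}
Let $\widehat Z$ apply $Z$ to a block from $i$ to $j$, and $F$ to the other blocks. Then $b\widehat Z+\widehat Zb$ is a coderivation along $\widehat F$. Its components lie on intervals containing $[i,j]$, and two such intervals overlap. Hence $\widehat F+b\widehat Z+\widehat Zb$ is again a coalgebra map. It commutes with $b$, and $\widehat Z$ creates no new breaks.
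\end{proof}

\section{Regular subdivision and orientation}\label{sec-sub}

A \emph{polygon} is a convex polygon $Q$ with at least three vertices, all in $A$. It lies between a cup $\lambda_Q$ and a cap $\ups_Q$ with the same ends. For a cap $\ups$, let $\Pi(\ups)$ be the unbounded convex set lying vertically below it. A \emph{region} is a polygon or a set $\Pi(\ups)$.

A \emph{subdivision} $P$ of a region $X$ is a decomposition into regions, called cells, which meet along common sides or vertices. If $X=Q$, put $\gamma_P=\lambda_Q$. If $X$ is unbounded, the tops of the unbounded cells join to form a path $\gamma_P$. Their junction points form the set $I_P$ of breaks. In both cases the bounded cells fill the area between $\gamma_P$ and the top of $X$.

Let $V_0(X)$ be the space of affine functions on $X$, required to be independent of $y$ when $X$ is unbounded. Let $G(X)$ be the space of their gradients. Let $V(P)$ be the space of continuous functions which belong to $V_0(c)$ on each cell $c$. The convex functions which bend along every interior side form an open cone
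$$
C(P)\subset V(P)/V_0(X).
$$
We call $P$ \emph{regular} if $C(P)$ is nonempty, and \emph{coarse} if $C(P)$ is a ray.

Let $E(P)$ be the set of non-vertical interior sides, directed to the right. Define
$$
\delta_P:\bigoplus_cG(c)\to\R^{E(P)},\qquad(\delta_Pg)_e=\langle g_{\text{above }e}-g_{\text{below }e},\,e\rangle .
$$
Its kernel is $V(P)$ modulo constants.

\begin{df}\label{generic}
The set $A$ is \emph{generic} if $\delta_P$ is onto for every regular subdivision $P$ of every region.
\end{df}

This excludes the exceptional webs of \cite{GMW}; compare \cite[\S5.2]{KSS}. The next lemma is close to a theorem of Whiteley \cite{Wh}. Its proof uses Steinitz's count for planar incidence graphs.

\begin{lm}
The non-generic configurations form a set of measure zero.
\end{lm}

\begin{proof}
Fix the combinatorial type of $P$. Take as variables the points $a_v$, heights $h_v$, and affine functions $\ell_c$. Impose $\ell_c(a_v)=h_v$ for each vertex $v$ of $c$, and $\partial_y\ell_c=0$ for each unbounded $c$. We regard the last equation as an incidence of $c$ with one more vertex $\infty$. Let $\mathscr Z$ be the open set of solutions at which the $\ell_c$ form a convex function $\psi$ with subdivision $P$.

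We claim that the differentials of the equations are independent on $\mathscr Z$. A relation among them is supported on a planar bipartite graph, whose nodes are cells and vertices. At a cell it gives a linear relation among the vectors $(1,a_v)$ and $(0,0,1)$, any three of which are independent. At a finite vertex $v$ it gives a linear relation among the vectors $(1,\nabla\ell_c)$. Any three of these are independent, since the gradients are distinct extreme points of the subdifferential of $\psi$ at $a_v$. So every node other than $\infty$ has degree at least four. A nonempty support with $n$ nodes would then have at least $2n-2$ edges. But a planar bipartite graph has at most $2n-4$.

Thus $\mathscr Z$ is a manifold. By Sard's theorem, almost every $A$ is a regular value of the projection of $\mathscr Z$ to configurations. For such $A$ the equations are independent in $(h,\ell)$ alone. By Euler's formula, their solution space $V(P)$ then has dimension $1+\sum_c\dim G(c)-|E(P)|$. This says that $\delta_P$ is onto.
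\end{proof}

From now on $A$ is generic.

\begin{lm}\label{refine}
Let $P$ be regular, and let $P_c$ be a regular subdivision of each cell $c$. Then the resulting subdivision $P'$ is regular, and
\begin{equation}\label{exact}
0\to V(P)\to V(P')\to\bigoplus_cV(P_c)/V_0(c)\to0
\end{equation}
is exact. Consequently, the choices of a coarse $P$ and a coarse subdivision of one of its cells correspond bijectively to the choices of a two-dimensional cone $C(P')$ and one of its two boundary rays.
\end{lm}

\begin{proof}
No side of $P$ is subdivided in $P'$. Take functions $\psi_c\in V(P_c)$. Since $\delta_P$ is onto, we can add elements of $V_0(c)$ so that the slopes agree along every interior side of $P$. After adding constants, the functions join continuously. This proves \eqref{exact}.

If each $\psi_c$ lies in $C(P_c)$, a small multiple of the joined function plus an element of $C(P)$ lies in $C(P')$. So $P'$ is regular. Conversely, the closure of a two-dimensional $C(P')$ contains no line, so it has two boundary rays. Each is the cone of a coarse $P$ refined by $P'$. By \eqref{exact}, exactly one cell of $P$ is refined, and its subdivision is coarse.
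\end{proof}

\subsubsection*{Orientation lines}
For a real vector space $U$, let $\det U$ be the rank one $\kk$-module generated by an orientation of $U$, placed in degree $\dim U$. Exact sequences give the usual isomorphisms of these graded lines \cite{KnM}. We write $\det C(P)$ for the line of $V(P)/V_0(X)$. For a polygon $Q$, put
$$
L_Q=\det G(Q)\otimes\bigl(\det\R^{\{\text{edges of }\lambda_Q\}}\bigr)^{-1}.
$$
It has degree $2-|\lambda_Q|$. Every interior non-vertical side is a lower side of exactly one bounded cell. So the surjection $\delta_P$ gives isomorphisms
\begin{equation}\label{orient}
\det C(P)\otimes L_Q\cong\bigotimes_cL_c,\qquad\det C(P)\otimes\kk\theta_{I_P}\cong\bigotimes_{c\text{ bounded}}L_c ,
\end{equation}
for subdivisions of $Q$ and of an unbounded region respectively. In the second one, $\theta_v$ is the inverse of the orientation given by the jump of $\partial_x\psi$ below $v$. By the multiplicativity of determinants, these isomorphisms are compatible with refinement through \eqref{exact}.

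\section{Maurer-Cartan equation and its algebra}\label{sec-mc}

Let $N=(N_{ij})$ be a collection of bimodules. A \emph{family} $\beta$ on $N$ consists of maps of degree zero
$$
\beta_Q:L_Q\to\Hom(N(\lambda_Q),N(\ups_Q)),
$$
one for each polygon.

Let $P$ be regular, and order its bounded cells by the value of $\partial_y\psi$, for some $\psi\in C(P)$. Starting from $\gamma_P$, we can replace $\lambda_c$ by $\ups_c$ for one cell after another, until we reach the top of the region. We call this the \emph{sweep}. Composing the maps $\beta_c$ along the sweep and using \eqref{orient}, we get a map $\beta_P(o)$ for each orientation $o$ of $C(P)$. It does not depend on the admissible order. For coarse $P$ we write $\beta_P$ for its value on the direction of the ray.

\begin{df}
The family $\beta$ is a \emph{Maurer-Cartan element}, and $(N,\beta)$ is an \emph{infrared datum}, if for all $Q$
\begin{equation}\label{MC}
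\F(\beta)_Q:=d\beta_Q+\sum_{P\text{ coarse in }Q}\beta_P=0.
\end{equation}
\end{df}

Define
$$
R_{ij}=\bigoplus_{\text{caps }\ups\text{ from }i\text{ to }j}N(\ups).
$$
Then $\Br(R)_{ij}$ is the sum of the terms $\theta_IN(\gamma)$, where $\gamma$ is any path from $i$ to $j$ and $I$ is a set of inner vertices containing all the low ones. A coarse subdivision of $\Pi(\ups)$ gives a map $\beta_P:\theta_{I_P}N(\gamma_P)\to N(\ups)$ of degree one. Put
$$
\mu=d+\sum_{P\text{ coarse, unbounded}}\beta_P ,
$$
and let $b_\beta$ be the corresponding operator on $\Br(R)$.

Let $d_\beta$ and $\Lambda_\beta$ be the linearizations at $\beta$ of $\F$ and of $b_\beta$. They are defined on families of any degree, by adjoining a variable of the opposite degree and square zero. The following is the basic identity of \cite{GMW,KKS,KSS}.

\begin{prop}\label{identities}
For every family $\beta$, we have $d_\beta\F(\beta)=0$ and $b_\beta^2=\pm\Lambda_\beta\F(\beta)$.
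\end{prop}

\begin{proof}
Since $b_\beta^2$ is a coderivation, it suffices to compute its component in $R$. In both identities, expand $d\beta_P$ by the Leibniz rule and substitute $d\beta_c=\F(\beta)_c-\sum\beta_{P_c}$. The terms containing $\F(\beta)$ are the ones in the statement.

Each remaining term is indexed by a coarse $P$ and a coarse subdivision $P_c$ of one cell. A bounded cell comes from the substitution, and an unbounded one from the composite of two operations. Let $\rho$ and $\rho_c$ be the directions of the two rays. The term is $-\beta_{P'}(\rho_c\wedge\rho)$ in the first case and $\beta_{P'}(\rho\wedge\rho_c)$ in the second, and these two expressions agree. The direction $\rho_c$ points from the boundary ray $\rho$ into $C(P')$. The two boundary rays therefore give opposite orientations, and the terms cancel in pairs by Lemma \ref{refine}.
\end{proof}

So an infrared datum defines a directed $A_\infty$ algebra $R(N,\beta)$.

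\begin{rem}
In the language of \cite{KKS,KSS}, equation \eqref{MC} is the Maurer-Cartan equation of the $L_\infty$ algebra $\mathfrak g$ of polygons, and $R(N,\beta)$ is the associated deformation of the algebra of infinite polygons. We use the grading of \cite{GMW}. Shifting $N_{ij}$ by $|S_{ij}|$ turns the degree $2-|\lambda_Q|$ into $3-|A\cap Q|$, which is the grading by secondary polytopes.
\end{rem}

\subsubsection*{Weight}
The \emph{weight} of a path from $i$ to $j$ is the signed area between it and $[ij]$. The weight of a component of a map is the weight of its output path minus that of its input path. Thus $\beta_P$ has weight equal to the total area of the bounded cells. A coarse subdivision without bounded cells has exactly one break. Therefore
\begin{equation}\label{weight}
b_\beta=b_0+(\text{terms of positive weight}),\qquad b_0=d+\sum_{v\text{ high}}\partial_v .
\end{equation}
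The operator $b_0$ preserves the path $\gamma$. If $\gamma$ has a high vertex $v$ at which breaks are allowed, then multiplication by $\theta_v$ contracts the part belonging to $\gamma$.

\begin{lm}\label{tau}
For every infrared datum, the projection $\tau:T_{ij}(R(N,\beta))\to N_{ij}$ onto the term $\gamma=[ij]$ is a quasi-isomorphism.
\end{lm}

\begin{proof}
Let $\gamma$ occur in $T_{ij}(R)$. If it had a vertex below $[ij]$, the one farthest below would be low. It would then be a break outside $S_{ij}$, which is impossible. Hence $[ij]$ is the only path of weight at most zero, and $\tau$ is a chain map. For any other $\gamma$, the vertex farthest above $[ij]$ is high and lies in $S_{ij}$. By \eqref{weight}, the kernel of $\tau$ has a finite filtration with contractible quotients.
\end{proof}

\section{Cubic Maurer-Cartan element}\label{sec-cubic}

A family is \emph{cubic} if it vanishes on all polygons other than triangles. Consider a triangle $i<v<j$, and the map from $G(Q)$ which records the slopes along the lower sides. If $v$ is high, this map is onto. Then $L_Q$ is generated by an affine function which vanishes on $[ij]$ and is positive at $v$. If $v$ is low, the map is an isomorphism and $L_Q=\kk$. Thus a cubic family consists of maps
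$$
\Delta_v:N_{ij}\to N_{iv}\otimes N_{vj}\quad(v\text{ high}),\qquad m_v:N_{iv}\otimes N_{vj}\to N_{ij}\quad(v\text{ low}),
$$
of degrees $1$ and $0$. We let them act on any $N(\gamma)$. Then $\Delta_v$ inserts a vertex $v\in S(\gamma)$, and $m_v$ deletes a low vertex $v$.

Suppose that all bounded cells of $P$ are triangles. A function $\psi\in V(P)$ is then determined by its restriction to $\gamma_P$ and by the free values $\psi(a_v)$ at the vertices inserted during the sweep. Filtering $\delta_P$ by the sweep shows that \eqref{orient} is induced by these coordinates. So, on the orientation $e_{v_1}\wedge e_{v_2}\wedge\cdots$ of the free values, $\beta_P$ is the composite along the sweep, where $\Delta_{v_1},\Delta_{v_2},\dots$ is the order of its odd factors from left to right.

\begin{lm}\label{cubic-eq}
A cubic family is a Maurer-Cartan element if and only if the following hold. For each quadrilateral with middle vertices $u,v$, the applicable one of the relations
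\begin{equation}\label{quad}
\Delta_u\Delta_v+\Delta_v\Delta_u=0,\qquad m_um_v=m_vm_u,\qquad\Delta_um_v=m_v\Delta_u
\end{equation}
holds. For each triangle with middle vertex $v$, the applicable one of
\begin{equation}\label{tri}
[d,\Delta_v]=-\sum_um_u\Delta_v\Delta_u,\qquad[d,m_v]=\sum_um_um_v\Delta_u
\end{equation}
holds, where $u$ runs over the points of $A$ inside the triangle.
\end{lm}

\begin{proof}
A regular triangulation with $n$ vertices has a cone of dimension $n-3$, so it is coarse only for $n=4$. The two triangulations of a quadrilateral have the same coordinates and opposite rays. This gives \eqref{quad}.

For a triangle with an interior vertex $u$, the ray consists of functions which vanish at the corners and are negative at $u$. Its direction is $-e_u$. If $v$ is high, $L_Q$ is generated by $e_v$. Since $-e_u\wedge e_v=e_v\wedge e_u$, we get $\beta_P=m_u\Delta_v\Delta_u$. If $v$ is low, we get $\beta_P=-m_um_v\Delta_u$.
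\end{proof}

Let $\beta$ be a cubic Maurer-Cartan element. For any path $\gamma$, let $H:N(\gamma)\to R$ delete low vertices until a cap remains. Deleting one low vertex leaves any other low vertex low, and the two deletions commute, by \eqref{quad} if they are adjacent. So $H$ is well defined.

\begin{lm}\label{cubic-alg}
For a cubic Maurer-Cartan element, $R(N,\beta)$ is a dg algebra. Its differential and product are
\begin{equation}\label{dg}
\mu^1=d+\sum_uH\Delta_u,\qquad z\cdot z'=H(z\otimes z'),
\end{equation}
where $u$ runs over the points above the given cap.
\end{lm}

\begin{proof}
If the bounded cells of $P$ are triangles, then $\dim C(P)$ is the number of breaks plus the number of inserted vertices. So a coarse $P$ has either one inserted vertex $u$ and no break, or one break $v$ and no inserted vertex. Up to scale and $V_0$, a function in $C(P)$ is as follows. In the first case it vanishes on $\gamma_P$ and equals $1$ at $u$. In the second case it equals $|x-x(a_v)|$ on $\gamma_P$. In both cases it is the lower convex envelope of these values, so $P$ is determined by its input.

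Conversely, for each input the envelope gives a coarse subdivision with the prescribed unbounded cells. In the first case the bounded cells are the triangles joining $u$ to the sides visible from it. In the second case all vertices lie on $\gamma_P$, so each bounded cell has one upper side and at least two lower sides. By \eqref{orient}, we have $1=1+\sum_c(2-|\lambda_c|)$, so these cells are triangles too. In both cases the free coordinate is positive on $C(P)$. This gives \eqref{dg}.
\end{proof}

Now let $B$ be a directed dg algebra and $N_{ij}=T_{ij}(B)$. For a path $\gamma$ we have
$$
N(\gamma)=\bigoplus_{I\subset S(\gamma)}\theta_I\,B(\gamma\cup I),\qquad\text{with differential}\quad D=d+\sum_{u\in S(\gamma)}\partial_uc_u .
$$
For a map with target $N(\gamma')$, let $\pi$ discard all terms with $I\not\subset S(\gamma')$.

\begin{thm}\label{cubic}
The formulas
$$
\Delta_v=-\pi\,\partial_v,\qquad m_v=\pi\,c_v
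$$
define a cubic Maurer-Cartan element $\beta_B$ on $T(B)$. The maps
$$
f=\pi:\Br(B)_{ij}\to N_{ij}\subset R_{ij}
$$
form a quasi-isomorphism $f:B\to R(T(B),\beta_B)$, and $\tau\circ T_{ij}(f)=\id$.
\end{thm}

\begin{proof}
In a composite of these operators, the intermediate projections can be omitted. Indeed, the path only moves upward. A variable $\theta_u$ discarded at one stage is never differentiated later, and it is discarded by the last projection.

The $\partial_v$ anticommute with each other. The $c_v$ commute with each other, by associativity, and with the $\partial_u$. This proves \eqref{quad}.

The projection for a triangle commutes with $\partial_uc_u$ when $u$ lies above the triangle. When $u$ lies inside, this term occurs only in the differential of the source. Hence
$$
[D,\Delta_v]=\sum_u\pi\,\partial_uc_u\partial_v,\qquad[D,m_v]=-\sum_u\pi\,\partial_uc_uc_v,
$$
with $u$ inside the triangle. On the other hand,
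$$
m_u\Delta_v\Delta_u=\pi\,c_u\partial_v\partial_u,\qquad m_um_v\Delta_u=-\pi\,c_uc_v\partial_u .
$$
This proves \eqref{tri}.

By Lemma \ref{cubic-alg}, the equation for $f$ to be a morphism is
$$
\pi b=D\pi+\sum_{v\in S_{ij}}\Delta_v\pi+\sum_{i<v<j}H(\pi\otimes\pi)\partial_v .
$$
For $v\in S_{ij}$, the term of the last sum is $-\Delta_v\pi$, so it cancels the middle sum. For $v$ below $[ij]$, the term is $\pi c_v\partial_v$. These remaining terms add up to $\pi b-D\pi$. So $f$ is a morphism.

The unbroken component of $\widehat f$ is the identity on $T_{ij}(B)$, which means $\tau\circ T_{ij}(f)=\id$. By Lemmas \ref{tau} and \ref{detect}, $f$ is a quasi-isomorphism.
\end{proof}

\begin{rem}\label{order-type}
The formulas of this section depend only on the left-to-right order and on which points lie above which segments. They do not change when $A$ passes through a non-generic configuration with these data fixed.
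\end{rem}

\section{Gauge equivalence and uniqueness}\label{sec-unique}

We define gauge transformations one polygon at a time. This avoids denominators.

\begin{lm}\label{gauge}
Let $(N,\beta)$ be an infrared datum. Let $\xi$ be a family of degree $-1$ supported on one polygon $Q_0$, and put $\beta'=\beta+d_\beta\xi$.
\begin{enumerate}
\item[(i)] $\beta'$ is a Maurer-Cartan element. It differs from $\beta$ by $d\xi$ on $Q_0$, and otherwise only on polygons containing $Q_0$.
\item[(ii)] For $h=\pm\Lambda_\beta\xi$ with a suitable sign, $1+h$ is an isomorphism from $R(N,\beta)$ to $R(N,\beta')$. It commutes with $\tau$.
\item[(iii)] On the interval spanned by $Q_0$, the component of $h$ from $\lambda_{Q_0}$ to $\ups_{Q_0}$ is $\pm\xi$. All its other components have greater weight.
\end{enumerate}
\end{lm}

\begin{proof}
Apply Proposition \ref{identities} to $\beta+\eta\xi$, where $\eta$ is a closed variable of degree one and square zero. This gives $d_\beta d_\beta\xi=0$, and $\Lambda_\beta d_\beta\xi=hb_\beta-b_\beta h$ for a suitable sign of $h$.

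A subdivision has at most one cell containing $Q_0$. So $\F$ and $b$ are affine in the components on such polygons. Hence $\F(\beta')=d_\beta d_\beta\xi=0$, and $b_{\beta'}=b_\beta+\nu$ with $\nu=hb_\beta-b_\beta h$.

Every term of $h$ or $\nu$ takes a path passing below $Q_0$ to a path passing above it. Therefore $\nu h=0$ and $h^2=0$, and $h$ cannot act on two blocks at once. It follows that $1+h$ is an invertible coalgebra map with $(1+h)b_\beta=b_{\beta'}(1+h)$. It commutes with $\tau$ because $h$ has positive weight.

For (iii), a subdivision on this interval whose only bounded cell is $Q_0$ must consist of $Q_0$ and the strips below its lower sides. This subdivision is coarse.
\end{proof}

\begin{df}
Two Maurer-Cartan elements on $N$ are \emph{gauge equivalent} if they are joined by a sequence of the moves in Lemma \ref{gauge}. A \emph{stabilization} of $(N,\beta)$ is a datum $(N\oplus U,\beta\oplus0)$ with every $U_{ij}$ contractible. Two infrared data are \emph{equivalent} if they are joined by isomorphisms, stabilizations and gauge equivalences.
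\end{df}

Each move is the time-one flow of the gauge vector field of $\xi$. So in characteristic zero it is a gauge equivalence in the usual sense. For a stabilization, the inclusion and the projection between $R(N,\beta)$ and $R(N\oplus U,\beta\oplus0)$ are strict morphisms. They are quasi-isomorphisms by Lemmas \ref{tau} and \ref{detect}. Thus equivalent data have quasi-isomorphic algebras.

\begin{lm}\label{descent}
If every $U_{ij}$ is contractible, then every Maurer-Cartan element on $N\oplus U$ is gauge equivalent to one of the form $\beta\oplus0$.
\end{lm}

\begin{proof}
We treat the polygons in order of increasing area. The complex in which $\beta_Q$ lies is the sum of $\Hom(N(\lambda_Q),N(\ups_Q))$ and a contractible complex. Suppose that the second component vanishes for all smaller polygons. By \eqref{MC}, the second component of $\beta_Q$ is then closed, hence exact. Remove it by Lemma \ref{gauge}.
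\end{proof}

\begin{prop}\label{unique}
Let $F:R(N,\beta)\to R(N,\beta')$ be a morphism such that $\tau\circ T_{ij}(F)$ is homotopic to $\tau$ for all $i<j$. Then $\beta$ and $\beta'$ are gauge equivalent.
\end{prop}

\begin{proof}
The two algebras have the same underlying graded bimodules, so we can write $F=\id+Y$. We will modify $F$ by Lemma \ref{homotopy}, and $(\beta',F)$ by Lemma \ref{gauge}, until $Y=0$ and $\beta'=\beta$. Both moves preserve the hypothesis.

We treat the intervals $[i,j]$ in order of increasing length. A move on $[i,j]$ affects only intervals containing it. So assume that $Y=0$ and $\beta'=\beta$ on all proper subintervals. The morphism equation on $[i,j]$ is then
\begin{equation}\label{morph}
Yb_\beta-\mu'^1Y=\mu'-\mu .
\end{equation}
Decompose $Y$ into components $Y_{\gamma\ups}$, where $\gamma$ is the input path and $\ups$ is the output cap. We treat the finitely many pairs $(\gamma,\ups)$ in order of increasing weight $w$. Assume that the components of smaller weight vanish, and that $\beta'_Q=\beta_Q$ for the polygons which span $[i,j]$ and have area less than $w$.

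In the $(\gamma,\ups)$ component of $\mu'-\mu$, a subdivision contributes only if it has a single bounded cell, which spans $[i,j]$. By \eqref{weight}, equation \eqref{morph} therefore gives
\begin{equation}\label{leading}
Y_{\gamma\ups}b_0-dY_{\gamma\ups}=
\begin{cases}
\pm(\beta'_Q-\beta_Q)&\text{if }(\gamma,\ups)=(\lambda_Q,\ups_Q),\\
0&\text{otherwise.}
\end{cases}
\end{equation}
There are three cases.

\emph{Case 1: $\gamma$ is not a cup.} Then $\gamma$ has a high vertex, and its part of the bar complex is contractible for $b_0$. So $Y_{\gamma\ups}$ is exact. Remove it by Lemma \ref{homotopy}. On $[i,j]$, the only other components which change have greater weight.

\emph{Case 2: $\gamma=\ups=[ij]$.} Here $w=0$, so $F$ has no components of negative weight on $[i,j]$. All other paths in $T_{ij}(R)$ have positive weight. Hence
$$
\tau\circ T_{ij}(F)=(\id+Y_{\gamma\ups})\,\tau .
$$
Since $\tau$ is a homotopy equivalence, the hypothesis shows that $Y_{\gamma\ups}$ is exact. Remove it as in Case 1.

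\emph{Case 3: $\gamma$ is a cup, and $\gamma,\ups$ are not both $[ij]$.} Then they bound a polygon $Q$ of area $w>0$. Apply Lemma \ref{gauge} to $\beta'$ with $\xi=\mp Y_{\gamma\ups}$, and compose $F$ with $1+h$. By part (iii) of that lemma, this removes $Y_{\gamma\ups}$. On $[i,j]$ it changes otherwise only components of greater weight, and values of $\beta'$ on $Q$ and on larger polygons. Now \eqref{leading} gives $\beta'_Q=\beta_Q$.

After finitely many steps we have $\beta'=\beta$.
\end{proof}

\begin{thm}\label{classification}
Let $B$ be a directed $A_\infty$ algebra, and let $\varphi_{ij}:T_{ij}(B)\to N_{ij}$ be quasi-isomorphisms. Then there are a Maurer-Cartan element $\beta$ on $N$ and a quasi-isomorphism $F:B\to R(N,\beta)$ such that $\tau\circ T_{ij}(F)$ is homotopic to $\varphi_{ij}$. The element $\beta$ is unique up to gauge equivalence.

The assignment $(N,\beta)\mapsto R(N,\beta)$ is a bijection from equivalence classes of infrared data to quasi-isomorphism classes of directed $A_\infty$ algebras. In particular, every infrared datum is equivalent to a cubic one.
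\end{thm}

\begin{proof}
We may assume that $B$ is a dg algebra. The mapping cylinder of $\varphi_{ij}$ splits in two ways, because $\Cone(\varphi_{ij})$ is contractible:
$$
T_{ij}(B)\oplus\Cone(\varphi_{ij})\cong N_{ij}\oplus\Cone(\id_{T_{ij}(B)}).
$$
The resulting map from $T_{ij}(B)$ to $N_{ij}$ is $\varphi_{ij}$. Stabilize $\beta_B$, carry it through this isomorphism, and apply Lemma \ref{descent}. We get a datum $(N,\beta)$ equivalent to $(T(B),\beta_B)$. Composing $f$ with the morphisms given by these steps, we get $F$.

Let $(\beta',F')$ be another solution. Apply Proposition \ref{unique} to the composite of $F'$ with a homotopy inverse of $F$. This proves uniqueness.

The assignment is onto by Theorem \ref{cubic}. Suppose that $F':B\to R(N,\beta')$ is any quasi-isomorphism. Take $\varphi=\tau\circ T(F')$, which is a quasi-isomorphism by Lemma \ref{tau}. By the above, $(N,\beta')$ is equivalent to $(T(B),\beta_B)$. So the assignment is injective.
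\end{proof}

\section{Rotation and wall-crossing}\label{sec-rot}

Rotating the half-plane is the same as rotating $A$. By Remark \ref{order-type}, a cubic datum and its algebra do not change until two points become vertically aligned. Suppose that this happens for one pair, with $a_p$ above $a_q$. Let $A^-$ and $A^+$ be nearby generic configurations, with $p$ to the left of $q$ in $A^-$ and to the right of $q$ in $A^+$. In this section, $i$ denotes a point to the left of both, and $j$ a point to the right of both.

Let $E$ and $E'$ be bimodules of types $pq$ and $qp$. Let $K:E\otimes E'\to\Phi_p$ be a closed map of degree $-1$. We call $E'$ an \emph{adjoint} of $E$ if $K$ identifies $\Hom(X,E'\otimes X')$ with the shift of $\Hom(E\otimes X,X')$ up to quasi-isomorphism, for all bimodules $X,X'$.

Consider cubic families $\beta^\mp$ on $A^\mp$, with $N^-_{pq}=E$, $N^+_{qp}=E'$, and the same bimodules on all other edges. We call them \emph{mates} if they agree on the triangles which do not have $pq$ as a side, and
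\begin{equation}\label{mates}
\begin{aligned}
m^+_q&=(1\otimes K)(\Delta^-_p\otimes1):&&N_{iq}\otimes E'\to N_{ip},\\
m^-_q&=-(K\otimes1)(1\otimes\Delta^+_p):&&E\otimes N_{qj}\to N_{pj}.
\end{aligned}
\end{equation}
Thus on each triangle the two maps correspond under the adjunction.

\subsubsection*{Mutation}
Let $B$ be a directed dg algebra on $A^-$ with $B_{pq}=E$. A \emph{coaction} is a closed right-linear map $\kappa:B_{qj}\to E'\otimes B_{pj}$ of degree one such that the product $E\otimes B_{qj}\to B_{pj}$ equals $-(K\otimes1)(1\otimes\kappa)$.

\begin{lm}
If $B_{pq}$ has an adjoint, then $B$ is quasi-isomorphic to a dg algebra with a coaction.
\end{lm}

\begin{proof}
A directed dg algebra consists of its first row, which is a right module, and the algebra on the remaining indices. Replace the row $B_{q\bullet}$ by its bar resolution. By adjunction, the module map $E\otimes B_{q\bullet}\to B_{p\bullet}$ is then homotopic to one of the required form. Homotopic module maps give quasi-isomorphic algebras on the indices from $p$ onward. Carry the earlier rows along this quasi-isomorphism one at a time, and make each strict by a bar resolution.
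\end{proof}

The \emph{mutation} $\Mut B$ is the algebra on $A^+$ obtained by replacing the $q$-th component by the cone of its evaluation map from the $p$-th component \cite[\S5]{Se}. Up to quasi-isomorphism, it depends only on the quasi-isomorphism class of $B$. Given a coaction, its new components are
$$
(\Mut B)_{iq}=B_{iq}\oplus\theta\,(B_{ip}\otimes E),\quad(\Mut B)_{qp}=E',\quad(\Mut B)_{qj}=B_{qj}\oplus(E'\otimes B_{pj}).
$$
Here $\theta$ has degree $-1$. The two cones are formed using the product and $\kappa$. The product through $q$ is the old product on the first summands. On $\theta(B_{ip}\otimes E)$ paired with a term beginning in $E'$, it is contraction by $-K$. On the mixed terms it is zero. The other products are the evident ones.

\begin{thm}\label{rotation}
Let $B$ be a directed dg algebra on $A^-$ with a coaction, and let $\beta^-=\beta_B$. Then $\beta^-$ has a mate $\beta^+$ which is a Maurer-Cartan element on $A^+$, and $R(N^+,\beta^+)$ is quasi-isomorphic to $\Mut B$.
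\end{thm}

\begin{proof}
Put $\Delta^+_p=\pi\kappa$, where $\kappa$ acts on the first factor of a bar word. Then the second formula in \eqref{mates} holds. Define $m_q^+$ by the first. Since $\Delta^-_p$ and $\Delta^+_p$ are odd, we have
\begin{equation}\label{same}
m^-_q\Delta^-_p=m^+_q\Delta^+_p:\ N_{iq}\otimes N_{qj}\to N_{ip}\otimes N_{pj}.
\end{equation}

We check the relations of Lemma \ref{cubic-eq} on $A^+$. If $pq$ is not a side of the polygon, it can occur only through the composite \eqref{same}. So the relation is the same as on $A^-$. If $pq$ is the right side, the relation follows from the one on $A^-$ by composing with $K$. If $pq$ is the left side, we use that $\kappa$ is closed, commutes with the $c_v$, and anticommutes with the $\partial_v$. The computation in Theorem \ref{cubic} then applies with $\kappa$ in place of $-\partial_p$.

Write $R^\mp=R(N^\mp,\beta^\mp)$. The edge between $p$ and $q$ is almost vertical. So a cap can contain it only as its last edge in $A^-$, or as its first edge in $A^+$. By \eqref{dg} and \eqref{same}, the algebras $R^-$ and $R^+$ agree on all components which do not begin or end at $q$. For the others we have
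$$
R^-_{iq}=R^+_{iq}\oplus(R^-_{ip}\otimes E),\qquad R^+_{qj}=R^-_{qj}\oplus(E'\otimes R^-_{pj}).
$$
The second summands are subcomplexes. The off-diagonal parts of the differentials are $H\Delta^-_p$ and $H\Delta^+_p$. The Leibniz rule in $R^+$ and \eqref{mates} show that $H\Delta^+_p$ is a coaction on $R^-$.

Define $R^+\to\Mut R^-$ by
$$
z\mapsto z-\theta\,H\Delta^-_pz\qquad(z\in R^+_{iq}),
$$
and by the identity on all other components. It is a chain map because the differential of $R^-$ squares to zero. It is left-linear by the Leibniz rule in $R^-$.

It remains to check products through $q$. For $z'\in R^-_{qj}$, both sides give $H(z\otimes z')$. For $z'$ beginning in $E'$, the product in $R^+$ is $Hm^+_q(z\otimes z')$. By \eqref{mates} this is the contraction of $H\Delta^-_pz$ with $z'$ by $K$, which is the product in $\Mut R^-$. So the map is a homomorphism.

On the $iq$ component it is a section of the quasi-isomorphism from the cone of $R^-_{ip}\otimes E\hookrightarrow R^-_{iq}$ to the quotient $R^+_{iq}$. Hence it is a quasi-isomorphism. Finally, $R^-$ is quasi-isomorphic to $B$ by Theorem \ref{cubic}.
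\end{proof}

\subsubsection*{The Morse case}
In this case an infrared datum can be stated without a direction, as in \cite{GMW}. Take a complex $N_e$ for each oriented edge, with a perfect symmetric pairing $N_e\otimes N_{\bar e}\to\det\R$. Regard $\beta_Q$ as a map from $\det G(Q)$ to the tensor product of the $N_e$ along the clockwise boundary of $Q$. The number $(\delta_Pg)_e$ does not change when $e$ and its two sides are reversed. So equation \eqref{MC}, gauge equivalence and stabilization make sense without a direction. We call such a datum a \emph{theory}.

Given a generic direction $\zeta$, we dualize the factors on the lower sides. This gives an infrared datum and an algebra $R_\zeta$. The two readings of a cubic theory on $A^\mp$ are mates, for one choice of the sign of $K$. The opposite signs in \eqref{mates} arise because the edge $pq$ is the second input of one triangle and the first input of the other.

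\begin{crl}\label{morse-rotation}
Suppose that all but finitely many directions are generic for $A$, and that no two segments are parallel. This holds for almost every $A$. For any theory and generic directions $\zeta,\zeta'$, the algebra $R_{\zeta'}$ is quasi-isomorphic to the result of applying to $R_\zeta$ the mutations determined by the rotation from $\zeta$ to $\zeta'$.
\end{crl}

\begin{proof}
Replacing the theory by an equivalent one changes no $R_\zeta$, up to quasi-isomorphism. By Theorem \ref{classification}, at any generic direction we may assume that it is $\beta_B$ for a dg algebra $B$. Since $K$ is a perfect pairing, $B$ has a coaction. Now apply Remark \ref{order-type} between two alignments, and Theorem \ref{rotation} at each alignment.
\end{proof}

\subsubsection*{Moving the critical values}
Theorem \ref{classification} identifies the classes of infrared data on any two generic configurations with the same left-to-right order, by keeping $R$ fixed.

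\begin{crl}\label{wall}
Suppose that $a_v$ crosses the segment $[ij]$ upward, and that no other collinearity occurs. If $(N,\beta)$ corresponds to $(N',\beta')$, then
$$
N'_{ij}\simeq\Cone\bigl(\beta_{ivj}:N_{iv}\otimes N_{vj}\to N_{ij}\bigr),
$$
and $N'_e\simeq N_e$ for every other edge $e$.
\end{crl}

\begin{proof}
The triangle $ivj$ contains no other point of $A$. So $\beta_{ivj}$ is closed, and its homotopy class is invariant under equivalence. We may therefore take $\beta=\beta_B$ and $\beta'$ to be the cubic elements of the same $B$. The only change in the sets $S_e$ is that $S_{ij}$ gains $v$. The new terms of $T_{ij}(B)$ form $\theta_v(N_{iv}\otimes N_{vj})$, and they are attached by $m_v$.
\end{proof}

\section{Fukaya category of Landau-Ginzburg model}\label{sec-app}

Identify $\C$ with $\R^2$ so that the upward rays from $a_1,\dots,a_r$, in this order, form a distinguished system of paths.

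\subsubsection*{Perverse schobers}
With these cuts, a perverse schober on $\C$ with singular set $A$ is given by spherical functors $F_i:\Phi_i\to\Psi$; see \cite{KS,AL,KSS}. Its Fukaya-Seidel monad is the directed algebra
$$
B_{ij}(z,z')=\Psi(F_iz,F_jz'),
$$
which we replace by an h-projective model. The monodromy around $a_v$ is the twist $t_v=\Cone(F_vF_v^R\to\id)$, where $F_v^R$ is the right adjoint.

The segment $[ij]$ crosses exactly the cuts of the points below it. Equivalently, it is obtained from the path passing above all intermediate points by moving that path across the points $v_1<\dots<v_n$ of $S_{ij}$. So the transport along $[ij]$ is
$$
\Psi(F_i-,\,t_{v_1}\cdots t_{v_n}F_j-).
$$
We have $\Psi(z,F_vF_v^Rz')\simeq\Psi(z,F_v-)\otimes\Psi(F_v-,z')$, and the counit becomes composition. Expanding the cones therefore identifies this transport with $T_{ij}(B)$.

The bimodule $B_{pq}$ is represented by $F_p^RF_q$, so it has an adjoint. A change of cuts replaces $F_q$ by $t_pF_q$, and changes the monad by mutation. Theorems \ref{classification} and \ref{rotation} now give the conjecture of \cite[\S5.5]{KSS}.

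\begin{thm}
Let a perverse schober on $\C$ have generic singular set, and let $N_{ij}$ be any models of its rectilinear transports. There is a Maurer-Cartan element $\beta$ on $N$ and a quasi-isomorphism from the Fukaya-Seidel monad to $R(N,\beta)$ which induces the given identifications of the transports. The element $\beta$ is unique up to gauge equivalence. When the half-plane rotates past a segment, the data on the two sides are represented by mates. \qed
\end{thm}

\subsubsection*{Lefschetz fibrations}
Let $W:M\to\C$ be an exact Lefschetz fibration with gradings, as in \cite{Se}, and let $\kk$ be a field of characteristic other than two. Let $V_i$ be the vanishing cycles of the rays. The Fukaya-Seidel category is generated by the directed algebra $B_{ij}=CF(V_i,V_j)$.

Let $N_{ij}$ be the Floer complex of the two vanishing cycles over the midpoint of $[ij]$. For a K\"ahler metric, the horizontal lifts of a straight line are the gradient lines of the real part of a rotation of $W$. So, when the intersection is transverse, $N_{ij}$ is generated by the solitons from the $i$-th critical point to the $j$-th.

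By the Picard-Lefschetz formula, $N_{ij}$ is quasi-isomorphic to the Floer complex of $V_i$ with the image of $V_j$ under the Dehn twists along $V_{v_1},\dots,V_{v_n}$. By \cite[Corollary 17.17]{Se}, the Dehn twist of $L$ along $V$ is isomorphic to the cone of $CF(V,L)\otimes V\to L$ in the derived Fukaya category of the fibre. Hence $N_{ij}\simeq T_{ij}(B)$. A change of the distinguished paths acts on $B$ by mutation \cite{Se}. Theorem \ref{classification} and Corollary \ref{morse-rotation} give the following.

\begin{thm}
Suppose that the critical values of $W$ are as in Corollary \ref{morse-rotation}. Then there is a single Maurer-Cartan element $\beta$ on the soliton complexes such that, for every generic direction $\zeta$, the algebra $R_\zeta(N,\beta)$ is quasi-isomorphic to the directed Fukaya-Seidel category of $W$ in that direction. Any theory which recovers this category in one generic direction is equivalent to $(N,\beta)$. \qed
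\end{thm}

\end{document}
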